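\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=0.9in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claimu}{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\ac}{ac}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}

\begin{document}
\title{The Erd\H os--Hajnal problem for digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Harutyunyan and McDiarmid conjectured that excluding any fixed digraph $H$ forces an acyclic set of polynomial size. We show that this is true only in the trivial case, when $H$ is itself acyclic.

If $H$ contains a directed triangle, and in particular for every non-transitive tournament, the size that can be guaranteed in an $n$-vertex digraph is $2^{(\log n)^{1/2+o(1)}}$. So the exponent $1/2$ in the classical argument of Erd\H os and Hajnal is best possible for digraphs. If all directed cycles of length at most $g$ are excluded, the exponent is $1-\Theta(1/g)$.

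It follows that the dichromatic number of digraphs with no directed triangle is not polynomially bounded in the stability number, and that the metric Ramsey theorem fails for quasimetrics.
\end{abstract}
\maketitle

\section{Introduction}

Digraphs in this paper are finite and have no loops, parallel arcs or directed cycles of length two. A digraph is \emph{$H$-free} if it has no subdigraph isomorphic to $H$. A set of vertices is \emph{acyclic} if it contains no directed cycle, and $\ac(G)$ is the largest size of an acyclic set in $G$. The \emph{girth} is the length of a shortest directed cycle. Logarithms are to base two.

Erd\H os and Hajnal~\cite{EH} asked whether excluding an induced subgraph forces a clique or stable set of polynomial size. Alon, Pach, and Solymosi~\cite{APS} showed that this is the same as asking whether excluding a subtournament forces a polynomial acyclic set in a tournament. Harutyunyan and McDiarmid (see~\cite{HLNT}) proposed that the host need not be a tournament. Say that $H$ has the \emph{directed Erd\H os--Hajnal property} if there exists $c>0$ such that $\ac(G)\ge\abs G^c$ for every $H$-free digraph $G$.

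\begin{conjecture}\label{conj:hm}
Every digraph has the directed Erd\H os--Hajnal property.
\end{conjecture}

The case where $H$ is a tournament has received the most attention, and as far as we know the conjecture was undecided even for the directed triangle. We settle it for every $H$.

\begin{theorem}\label{thm:char}
A digraph has the directed Erd\H os--Hajnal property if and only if it has no directed cycle.
\end{theorem}

(The ``if'' part is Ramsey's theorem. If $H$ is acyclic, then it is contained in every tournament on $2^{\abs H-1}$ vertices. So the underlying graph of an $H$-free digraph has bounded clique number, and hence a stable set of polynomial size.)

This is in contrast with the recent run of positive results for graphs and tournaments. Nguyen, Scott, and Seymour~\cite{NSS} proved a polynomial bound for graphs of bounded VC-dimension, and deduced one for tournaments excluding any two-colourable tournament. Their exponent was improved by Sun, Wang, and Zeng~\cite{SWZ}. Polynomial bounds for graphs excluding a path were obtained by Nguyen~\cite{Ng} and by Huang, Zhou, and Zhou~\cite{HZZ}. For an arbitrary excluded graph, Erd\H os and Hajnal found a clique or stable set of size $2^{c\sqrt{\log n}}$, and Buci\'c, Nguyen, Scott, and Seymour~\cite{BNSS} raised this to $2^{c\sqrt{\log n\log\log n}}$.

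The theorem of~\cite{NSS} does extend to digraphs whose in-neighbourhoods have bounded VC-dimension. Order the vertices and form the graph of backward arcs. This graph has bounded VC-dimension, and its cliques and stable sets are acyclic. Without such a hypothesis, we will see that no argument valid for digraphs can beat the bound in~\cite{BNSS}, beyond the value of $c$. Let $a_H(n)$ be the minimum of $\ac(G)$ over all $n$-vertex $H$-free digraphs $G$.

\begin{theorem}\label{thm:triangle}
For every digraph $H$ containing a directed triangle, there exist $c,C>0$ such that for all large $n$,
\[2^{c\sqrt{\log n}}\le a_H(n)\le 2^{C\sqrt{\log n\log\log n}}.\]
\end{theorem}

Every non-transitive tournament contains a directed triangle, so this determines the exponent for all of them. Longer cycles behave differently. Let $a_g(n)$ be the minimum of $\ac(G)$ over all $n$-vertex digraphs of girth greater than $g$.

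\begin{theorem}\label{thm:girth}
For every integer $g\ge3$ there exists $C>0$ such that for all large $n$,
\[\left(\tfrac12\log n\right)^{1-1/\lceil g/2\rceil}\le\log a_g(n)\le C(\log n)^{1-1/g}(\log\log n)^{1/g}.\]
\end{theorem}

A digraph of girth greater than $\abs H$ is $H$-free whenever $H$ has a directed cycle. So Theorem~\ref{thm:girth} implies Theorem~\ref{thm:char}.

The main work is in the two upper bounds, which use different constructions. Both give the vertices independent random labels and join them using a Cayley expander (Section~\ref{sec:exp}). In Section~\ref{sec:tri} we destroy triangles by deleting a rare set of arcs. In Section~\ref{sec:girth} we take a union of many digraphs, any $g$ of which have a common reason for containing no short cycle. The lower bounds are in Section~\ref{sec:lower}, and two applications are in Section~\ref{sec:app}.

We should say what is not proved here. Our digraphs are sparse, so the theorems do not decide the corresponding questions for graphs or for tournaments as hosts. We also leave open the $\log\log n$ factor in Theorem~\ref{thm:triangle}, and the exact exponent in Theorem~\ref{thm:girth} for $g\ge4$.

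\section{Expanders with no short relations}\label{sec:exp}

We need a subset of a cyclic group that is equidistributed and yet satisfies no short unbalanced linear relation. A random subset has both properties.

\begin{lemma}\label{lem:exp}
There exists $\Delta_0$ such that for all integers $k\ge2$ and $\Delta\ge\max(\Delta_0,20\cdot2^k)$, there are a prime $p\in[\Delta^k,\Delta^{k+1}]$ and a sequence $s_1,\ldots,s_\Delta\in\Z_p$ with the following properties, where $\Sigma:=\{s_1,\ldots,s_\Delta\}$ and $\lambda:=\Delta^{-1/3}$:
\begin{itemize}
\item[\upshape(a)] if $t\le k$, and $x_1,\ldots,x_t\in\Sigma$, and $e_1,\ldots,e_t\in\{-1,1\}$ have nonzero sum, then $\sum e_ix_i\ne0$;
\item[\upshape(b)] $\abs*{\frac1\Delta\sum_{j}e^{2\pi i\xi s_j/p}}\le\lambda$ for all nonzero $\xi\in\Z_p$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a prime $p$ between $10(2\Delta)^k$ and $20(2\Delta)^k$, and choose the $s_j$ independently and uniformly. There are at most $2(2\Delta)^k\le p/5$ signed sums to consider in (a). Each is a nonzero linear form in the $s_j$, and so vanishes with probability $1/p$.

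By Hoeffding's inequality, applied to real and imaginary parts, (b) fails with probability at most $4pe^{-\Delta^{1/3}/4}$. This is less than $1/2$ for large $\Delta_0$, because $\log p\le(\log\Delta)^2$. This proves Lemma~\ref{lem:exp}.
\end{proof}

Property (b) will be used in two forms. The first is the expander mixing lemma.

\begin{lemma}\label{lem:mix}
With notation as in Lemma~\ref{lem:exp}, if $X,Y\subseteq\Z_p$ and $X\cap(Y+\Sigma)=\emptyset$, then $\abs X\abs Y\le\lambda^2p^2$.
\end{lemma}

\begin{proof}
Let $\alpha:=\abs X/p$ and $\beta:=\abs Y/p$. Choose $y\in\Z_p$ and $j\in[\Delta]$ uniformly. By Fourier inversion, (b) and Cauchy--Schwarz, the probability that $y\in Y$ and $y+s_j\in X$ is at least $\alpha\beta-\lambda\sqrt{\alpha\beta}$. This probability is zero, which proves Lemma~\ref{lem:mix}.
\end{proof}

The second is a version for several coordinates at once.

\begin{lemma}\label{lem:multimix}
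With notation as in Lemma~\ref{lem:exp}, let $f\ge1$ and $\eps>0$ satisfy $\lambda p^\eps\le1/(4f)$. Let $\nu,\nu'$ be probability distributions on $\Z_p^f$. Suppose that for every nonempty $I\subseteq[f]$, the projections of $\nu$ and $\nu'$ to $\Z_p^I$ give every point probability at most $3p^{-(1-\eps)\abs I}$. Then there exist $x,y$ in the supports of $\nu,\nu'$ respectively with $y-x\in\Sigma^f$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the distribution of $s_j$ for uniform $j\in[\Delta]$. Choose $x,y,s$ independently from $\nu,\nu',\sigma^{\otimes f}$. Writing hats for characteristic functions, we have
\[p^f\Pr(y-x=s)=\sum_{\xi\in\Z_p^f}\widehat{\nu'}(\xi)\,\overline{\widehat\nu(\xi)}\prod_{c\in[f]}\overline{\widehat\sigma(\xi_c)}.\]
The term $\xi=0$ equals $1$. Now let $I\ne\emptyset$. By Parseval's identity in $\Z_p^I$, the sum of $\abs{\widehat\nu(\xi)}^2$ over all $\xi$ supported within $I$ is at most $3p^{\eps\abs I}$, and the same holds for $\nu'$. So by (b) and Cauchy--Schwarz, the terms with support exactly $I$ contribute at most $3(\lambda p^\eps)^{\abs I}$ in absolute value. Summing over $I$ gives at most $3(e^{1/4}-1)<1$. Hence $\Pr(y-x=s)>0$. This proves Lemma~\ref{lem:multimix}.
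\end{proof}

\section{Excluding the directed triangle}\label{sec:tri}

In this section we prove the upper bound in Theorem~\ref{thm:triangle}. The vertices are the leaves of a binary tree, and each level of the tree has its own copy of the expander. In any triangle, one vertex branches off before the other two. If the triangle is directed, those two vertices are in an unlikely relative position at that level, and we simply leave such pairs nonadjacent.

To bound the acyclic sets, we show that they can be trapped in a small family of sets of small measure. This last device is familiar from the method of containers~\cite{KW} and from randomized Ramsey constructions such as~\cite{AR,MV}.

Let $D$ be large and $n:=2^D$. Apply Lemma~\ref{lem:exp} with $k=6$ and $\Delta=2^{\lceil\sqrt{D\log D}\rceil}$, and put
\[Q:=(\Sigma+\Sigma)\cup-(\Sigma+\Sigma).\]
Then $\abs Q\le2\Delta^2\le\lambda p$. By (a), $0\notin Q$ and no three elements of $Q$ sum to zero. Since $Q=-Q$, it follows that
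\begin{equation}\label{eq:Q}
\text{no two elements of a translate of $Q$ differ by an element of $Q$.}
\end{equation}

Let $V:=\{0,1\}^D$. The \emph{level} of two distinct vertices is the first position at which they differ. Give each $v\in V$ labels $\ell_1(v),\ldots,\ell_D(v)\in\Z_p$, and say that $u,v$ \emph{conflict at $i$} if $\ell_i(u)-\ell_i(v)\in Q$. Define $G$ on $V$ as follows. If $u,v$ have level $j$, then $uv$ is an arc when
\begin{itemize}
\item $\ell_j(v)-\ell_j(u)\in\Sigma$; and
\item $u,v$ do not conflict at any $i<j$.
\end{itemize}

\begin{lemma}\label{lem:notri}
For every choice of labels, $G$ has no directed cycle of length two or three.
\end{lemma}

\begin{proof}
A cycle of length two would give $0\in\Sigma+\Sigma$. Any three vertices can be named $u,v,w$ so that both pairs containing $w$ have the same level $j$, and $u,v$ have level greater than $j$. Suppose that they form a directed triangle, say with arcs $wu,uv,vw$. Then
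\[\ell_j(u)-\ell_j(v)=(\ell_j(u)-\ell_j(w))+(\ell_j(w)-\ell_j(v))\in\Sigma+\Sigma.\]
So $u,v$ conflict at $j$, and $uv$ is not an arc, a contradiction. This proves Lemma~\ref{lem:notri}.
\end{proof}

Next we describe the traps. For $i\in[D]$, a \emph{test of index $i$} is a set $Z\subseteq\Z_p^i$ of one of the following two kinds.
\begin{itemize}
\item For $X\subseteq\Z_p$ with $\abs X\le\lambda p$, the set $Z:=\{x:x_i\in X\}$.
\item For a list $F$ of $p^2$ vectors in $\Z_p^i$, the set $Z:=\{x:\abs{Y(x)}\ge\lambda p,\ x_i\notin Y(x)+\Sigma\}$, where
\[Y(x):=\{y_i:y\in F,\text{ and }x_h-y_h\notin Q\text{ for all }h<i\}.\]
\end{itemize}
A vertex $v$ \emph{passes} the test if $(\ell_1(v),\ldots,\ell_i(v))\in Z$. Let $r:=\lceil D/\log(1/\lambda)\rceil$; thus $r\le D$ and $\lambda^r\le1/n$.

\begin{lemma}\label{lem:tests}
The labels can be chosen so that, for any $r$ tests with distinct indices, fewer than $p^4$ vertices pass them all.
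\end{lemma}

\begin{proof}
Choose all labels independently and uniformly. Once $x_1,\ldots,x_{i-1}$ are fixed, a test of index $i$ permits at most $\lambda p$ values of $x_i$. For the second kind this follows from Lemma~\ref{lem:mix}, because $Y(x)$ does not depend on $x_i$. Revealing the labels in order, we see that a given vertex passes $r$ given tests with distinct indices with probability at most $\lambda^r\le1/n$.

Hence, with $s:=p^4$, the probability that at least $s$ vertices pass them is at most $\binom nsn^{-s}\le2^{1-s}$. There are at most $D(2^p+p^{Dp^2})\le2^{p^3}$ tests, and so at most $2^{Dp^3}$ choices of $r$ tests. Since $p$ is much larger than $D$, the union bound proves Lemma~\ref{lem:tests}.
\end{proof}

The key step is that an acyclic set can always be made to yield something new, at a cost polynomial in $D$.

\begin{lemma}\label{lem:step}
Let $S$ be an acyclic set with $\abs S\ge2$, whose vertices agree in their first $d$ positions. Then there exist $j\in[D]$ with $j>d$, and $S'\subseteq S$ with $\abs{S'}\ge\abs S/(16D^2)$, such that the vertices of $S'$ agree in their first $j$ positions and either:
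\begin{itemize}
\item there is a test of index $j$ passed by all vertices of $S'$; or
\item for some $i<j$, two vertices of $S$ conflict at $i$, no two vertices of $S'$ conflict at $i$, and there is a test of index $i$ passed by all vertices of $S'$.
\end{itemize}
\end{lemma}

\begin{proof}
Descend the binary tree, always moving to a child containing at least as many vertices of $S$ as its sibling. In $D$ steps we discard $\abs S-1$ vertices. So at some level $j$, both children contain at least $\abs S/(2D)$ vertices of $S$. Call these two sets $S_0,S_1$; necessarily $j>d$.

Order $S$ so that all its arcs go forwards. Take the shortest initial segment containing at least half of $S_0$ or at least half of $S_1$, say of $S_0$. Let $A$ be the part of $S_0$ in this segment, and $B$ the part of $S_1$ outside it. Then $\abs A,\abs B\ge\abs S/(4D)$, every pair in $A\times B$ has level $j$, and there is no arc from $B$ to $A$.

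Suppose that for some $i<j$, some $u\in A$ conflicts at $i$ with at least $\abs B/(4D)$ vertices of $B$. Let $S'$ be the set of these vertices. Their $i$th labels lie in $\ell_i(u)+Q$, so they pass a test of the first kind, and by~\eqref{eq:Q} no two of them conflict at $i$. The second outcome holds.

We may therefore assume that for each $u\in A$, the set $B_u$ of vertices in $B$ that do not conflict with $u$ at any $i<j$ has size at least $3\abs B/4$. Say that a value in $\Z_p$ is \emph{heavy for $u$} if it is the $j$th label of at least $\abs B/(4p)$ vertices of $B_u$. At least $\abs B/2$ vertices of $B_u$ have heavy labels. If some $u$ has at most $\lambda p$ heavy values, then these vertices pass a common test of the first kind, and the first outcome holds.

Thus we may assume that every $u\in A$ has more than $\lambda p$ heavy values. Sample $p^2$ vertices of $B$ independently and uniformly. For fixed $u$, the probability that some value heavy for $u$ is not the $j$th label of a sampled vertex of $B_u$ is at most $pe^{-p/4}\le1/2$. So we may fix a sample for which this failure occurs for at most half of $A$. Let $S'$ be the rest of $A$, and let $F$ list the vectors $(\ell_1(v),\ldots,\ell_j(v))$ of the sampled vertices $v$.

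Let $u\in S'$ and $x:=(\ell_1(u),\ldots,\ell_j(u))$. Then $Y(x)$ contains every value heavy for $u$, so $\abs{Y(x)}\ge\lambda p$. Also $x_j\notin Y(x)+\Sigma$, since otherwise there would be an arc from $B_u$ to $u$. So $u$ passes the test of the second kind defined by $F$, and the first outcome holds. This proves Lemma~\ref{lem:step}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:triangle}]
Choose labels as in Lemma~\ref{lem:tests}, and let $S^*$ be acyclic. We maintain a set $S\subseteq S^*$, an integer $d$, and sets $J\subseteq I\subseteq[d]$ such that:
\begin{itemize}
\item the vertices of $S$ agree in their first $d$ positions;
\item for each $i\in I$, there is a test of index $i$ passed by all of $S$; and
\item for each $i\in J$, no two vertices of $S$ conflict at $i$.
\end{itemize}
Start with $S=S^*$, $d=0$ and $I=J=\emptyset$. While $\abs S\ge2$ and $\abs I<r$, apply Lemma~\ref{lem:step}, and replace $S,d$ by $S',j$. In the first outcome add $j$ to $I$; it was not there before. In the second add $i$ to both $I$ and $J$; it was not in $J$ before.

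Each step increases $\abs I+\abs J$, so there are at most $2r$ steps. At the end $\abs S<p^4$, by Lemma~\ref{lem:tests}. Since $r=O(\sqrt{D/\log D})$ and $\log p=O(\sqrt{D\log D})$, we obtain
\[\log\abs{S^*}\le2r\log(16D^2)+4\log p=O(\sqrt{D\log D}).\]
By Lemma~\ref{lem:notri}, $G$ is $H$-free whenever $H$ contains a directed triangle. For general $n$, take $D=\lceil\log n\rceil$ and pass to an induced subdigraph. This proves the upper bound.
\end{proof}

\section{Excluding all short cycles}\label{sec:girth}

Deleting rare pairs does not handle longer cycles, because a longer cycle can have several vertices on each side of its first branching. Instead we give each vertex many coordinates, each of which by itself rules out short cycles. An arc will have to respect only a small fraction of the coordinates, but any $g$ arcs will respect a common one. There are $T$ kinds of arc. We will show that it is expensive for a set to be acyclic with respect to one kind, and that these costs accumulate.

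For the accumulation we use Finner's generalization of H\"older's inequality~\cite{Fi}.

\begin{theorem}\label{thm:finner}
Let $(X_c)_{c\in\mathcal C}$ be a finite family of independent random variables. Let $F_1,\ldots,F_T\subseteq\mathcal C$, with each $c\in\mathcal C$ in exactly $g$ of these sets. If $E_j$ is an event determined by $(X_c)_{c\in F_j}$ for each $j$, then $\Pr(E_1\cap\cdots\cap E_T)\le\prod_j\Pr(E_j)^{1/g}$.
\end{theorem}

Let $T_0\ge19$ be a sufficiently large absolute constant. Let $g\ge3$ and $T\ge\max(2g,T_0)$ be integers, and put
\[f:=\binom{T-1}{g-1},\qquad\Delta:=(4f)^6,\qquad\eps:=\frac1{6(g+1)}.\]
Since $f\ge\max(T-1,2^{g-1})$, Lemma~\ref{lem:exp} applies with $k=g$. From $\Delta^g\le p\le\Delta^{g+1}$ we get $2\le p^\eps\le\Delta^{1/6}$, and so $\lambda p^\eps\le1/(4f)$.

Let $\mathcal C$ be the set of all $g$-subsets of $[T]$, and let $F_j:=\{c\in\mathcal C:j\in c\}$; thus $\abs{F_j}=f$. For strings $a,b\in\Z_p^f$, write $a\Rightarrow b$ if $a\ne b$ and $b_t-a_t\in\Sigma$, where $t$ is the first position at which they differ. Take $n$ vertices, and give each vertex $v$ independent uniformly random strings $z_c(v)\in\Z_p^f$ for $c\in\mathcal C$. Say that $uv$ is a \emph{$j$-arc} if $z_c(u)\Rightarrow z_c(v)$ for all $c\in F_j$. Let $G$ consist of all $j$-arcs, for all $j\in[T]$.

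\begin{lemma}\label{lem:girth}
For every choice of strings, $G$ has no directed cycle of length at most $g$.
\end{lemma}

\begin{proof}
Suppose that there is such a cycle. Choose for each of its arcs some $j$ for which it is a $j$-arc, and let $c\in\mathcal C$ contain all the chosen indices. Then $z_c(u)\Rightarrow z_c(v)$ for every arc $uv$ of the cycle.

Consider the first position at which the strings $z_c(v)$ on the cycle are not all equal. Along each arc, the digit in this position changes by $0$ or by an element of $\Sigma$, and not always by $0$. These changes sum to zero, contrary to Lemma~\ref{lem:exp}(a). This proves Lemma~\ref{lem:girth}.
\end{proof}

The next lemma estimates the cost of one kind of arc. Its proof repeatedly fixes digits that are too concentrated, as in the density-restoring partitions of G\"o\"os, Pitassi, and Watson~\cite{GPW}.

\begin{lemma}\label{lem:cost}
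Let $s:=p^{3f}$, let $j\in[T]$, and let $v_1,\ldots,v_s$ be distinct vertices. The probability that there is no $j$-arc $v_bv_a$ with $a<b$ is at most $p^{-\eps fs/3}$.
\end{lemma}

\begin{proof}
Call this event $E$, and let $U:=\{v_1,\ldots,v_s\}$. A \emph{cell} prescribes a prefix, possibly empty, for each of the strings $z_c$ with $c\in F_j$. Its \emph{depth} is the total length of these prefixes. A given vertex lies in a given cell of depth $t$ with probability $p^{-t}$.

\begin{claimu}
If $E$ holds, then for every nonempty $W\subseteq U$ there is a cell of some depth $t$, with $f\le t<2f$, containing at least $p^{-(1-\eps)t}\abs W$ vertices of $W$.
\end{claimu}

\begin{proof}[Proof of the claim]
Start with the cell of depth zero. Suppose that the current cell has depth $t<f$, and contains a set $W'\subseteq W$ with $\abs{W'}\ge p^{-(1-\eps)t}\abs W$. For $v\in W'$, let $x(v)\in\Z_p^{F_j}$ record the next digit of each of its strings after the prescribed prefix.

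We show that for some nonempty $I\subseteq F_j$, at least a $p^{-(1-\eps)\abs I}$ fraction of $W'$ have the same restriction of $x(v)$ to $I$. Suppose not. Then $\abs{W'}\ge2$, so $W'$ can be split into an earlier and a later part in the order $v_1,\ldots,v_s$, each containing at least a third of $W'$. The distributions of $x(v)$ on these two parts satisfy the hypothesis of Lemma~\ref{lem:multimix}. So there exist $u$ in the later part and $v$ in the earlier part with $x(v)-x(u)\in\Sigma^{F_j}$. Since $u,v$ lie in the same cell and $0\notin\Sigma$, it follows that $uv$ is a $j$-arc, contrary to $E$.

Now extend the prefixes indexed by $I$ by their popular digits. The depth increases by $\abs I\in[1,f]$, and the lower bound on the number of vertices is preserved. Stopping when the depth first reaches at least $f$ proves the claim.
\end{proof}

Suppose that $E$ holds. While at least $s/2$ vertices of $U$ are uncovered, apply the claim to the set of uncovered vertices, and mark those in the resulting cell as covered. We obtain cells of depths $t_1,\ldots,t_m\in[f,2f)$ that cover more than half of $U$. Counting the newly covered vertices at each step gives $\sum_i(s/2)p^{-(1-\eps)t_i}\le s$. Consequently
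\[m\le2p^{2f}\qquad\text{and}\qquad\sum_ip^{-t_i}\le2p^{-\eps f}.\]

There are at most $(f+1)^fp^{2f}\le p^{3f}$ cells of depth less than $2f$. So the number of possible families of cells is at most $(p^{3f})^{2p^{2f}}\le2^s$. A fixed family satisfying the displayed inequalities covers half of $U$ with probability at most $2^s(2p^{-\eps f})^{s/2}$. Hence
\[\Pr(E)\le(8p^{-\eps f/2})^s\le p^{-\eps fs/3},\]
where we used $p^\eps\ge2$ and $f\ge18$. This proves Lemma~\ref{lem:cost}.
\end{proof}

\begin{theorem}\label{thm:general}
With $g,T,f,p$ as above, for every $n\le p^{fT/(25g^2)}$ there is an $n$-vertex digraph $G$ with girth greater than $g$ and $\ac(G)<p^{3f}$.
\end{theorem}

\begin{proof}
Let $s:=p^{3f}$. If $G$ has an acyclic set of size $s$, then there is a sequence of $s$ distinct vertices with no backward arc. Fix a sequence, and let $E_j$ be the event that it has no backward $j$-arc. Then $E_j$ is determined by the variables $X_c:=(z_c(v))_v$ with $c\in F_j$, and each $c$ lies in exactly $g$ of the sets $F_j$. By Theorem~\ref{thm:finner} and Lemma~\ref{lem:cost},
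\[\Pr(E_1\cap\cdots\cap E_T)\le p^{-\eps fsT/(3g)}\le p^{-fsT/(24g^2)}<n^{-s}.\]
There are at most $n^s$ sequences, so with positive probability $\ac(G)<s$. Together with Lemma~\ref{lem:girth}, this proves Theorem~\ref{thm:general}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:girth}]
Fix $g$. As $T\to\infty$ we have $f=\Theta(T^{g-1})$ and $\log p=\Theta(\log T)$. Given a large $n$, take the least $T$ for which Theorem~\ref{thm:general} applies. Then $\log n=\Theta(T^g\log T)$, so $T=\Theta((\log n/\log\log n)^{1/g})$. Thus
\[\log a_g(n)\le3f\log p=O(T^{-1}\log n)=O\big((\log n)^{1-1/g}(\log\log n)^{1/g}\big).\]
This proves the upper bound.
\end{proof}

\section{Lower bounds}\label{sec:lower}

Both lower bounds rest on one observation. If $A,B$ are disjoint and there is no arc from $A$ to $B$, then the union of an acyclic subset of $A$ and an acyclic subset of $B$ is acyclic. The first bound is the argument of Erd\H os and Hajnal~\cite{EH}, which we include for completeness.

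\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:triangle}]
By adding arcs to $H$, we may assume that it is a tournament on $[h]$. Let $G$ be $H$-free with $n$ vertices. Put $a:=\ac(G)$, $x:=1/(2a)$ and $K:=4h^2(2a)^h$. For $1\le m\le n$, let $\phi(m)$ be the minimum of $\ac(G[X])$ over all $X$ with $\abs X\ge m$. We show that $\phi(Km)\ge2\phi(m)$ whenever $Km\le n$.

Let $\abs X\ge Km$, and choose disjoint $X_1,\ldots,X_h\subseteq X$, each of size at least $\abs X/(2h)$. We try to embed $H$ greedily. At step $i$ we look for $v\in X_i$ that, for every $k>i$, is joined to at least $x\abs{X_k}$ vertices of $X_k$ in the direction that $H$ prescribes. If there is one, we shrink each $X_k$ to these neighbours and continue.

Since $G$ is $H$-free, some step $i$ fails. Then for some $k>i$ there exists $A\subseteq X_i$ with $\abs A\ge\abs{X_i}/h$, all of whose vertices have fewer than $x\abs{X_k}$ neighbours in $X_k$ in the prescribed direction. Both $A$ and $X_k$ have size at least $2m$.

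Let $A'$ be a largest acyclic subset of $A$, so that $\phi(m)\le\abs{A'}\le a$. At least half of $X_k$ is not joined to $A'$ in the prescribed direction, and this half contains an acyclic set of size $\phi(m)$. Hence $\phi(Km)\ge2\phi(m)$.

Iterating gives $\log a+1\ge\log n/\log K$. Since $\log K=O(1+\log a)$, this proves the lower bound.
\end{proof}

With larger girth we can do better by growing balls, in the spirit of Seymour~\cite{Se}.

\begin{theorem}\label{thm:balls}
Let $r\ge1$, and let $G$ be a digraph with $n\ge2$ vertices and girth greater than $2r+1$. Let $L:=(\log\ac(G))^{1/r}$. Then $\ac(G)\ge n^{1/(L+1)}$.
\end{theorem}

\begin{proof}
Let $a:=\ac(G)$ and $\theta:=1/(L+1)$. Any two vertices form an acyclic set, so $L\ge1$. We prove by induction on $\abs X$ that $\ac(G[X])\ge\abs X^\theta$ for all $X\subseteq V(G)$. This is clear if $\abs X\le2^{L+1}$, so assume that $\abs X>2^{L+1}$. For $v\in X$, let $B_i^+(v)$ be the set of vertices at distance at most $i$ from $v$ in $G[X]$, and let $B_i^-(v)$ be the set of those at distance at most $i$ to $v$.

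\begin{claimu}
There exists $v\in X$ with $\abs{B_1^+(v)},\abs{B_1^-(v)}\ge\abs X/a$.
\end{claimu}

\begin{proof}[Proof of the claim]
Suppose not. Repeatedly pick a remaining vertex $v$ and delete the smaller of $B_1^+(v),B_1^-(v)$. We pick more than $a$ vertices. Each has no out-neighbour or no in-neighbour among those picked later, so they form an acyclic set, a contradiction. This proves the claim.
\end{proof}

Fix such a vertex $v$, and omit it from the notation. By the girth hypothesis, $B_r^+$ and $B_r^-\setminus\{v\}$ are disjoint, and there is no arc from the first to the second. If $\abs{B_r^+},\abs{B_r^-}\ge2^{-L}\abs X$, then by induction
\[\ac(G[X])\ge2(2^{-L-1}\abs X)^\theta=\abs X^\theta.\]

So, reversing all arcs if necessary, we may assume that $\abs{B_r^+}<2^{-L}\abs X$. Put $m_i:=\log(\abs X/\abs{B_i^+})$. Then $m_r>L$, while $m_1\le\log a=L^r$. Hence there exists $i$ with $1\le i<r$ and $m_i\le Lm_{i+1}$. Let $\mu:=\abs{B_{i+1}^+}/\abs X<1$, so that $\abs{B_i^+}\ge\mu^L\abs X$. There is no arc from $B_i^+$ to $X\setminus B_{i+1}^+$. By induction,
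\[\ac(G[X])\ge\big(\mu^{L\theta}+(1-\mu)^\theta\big)\abs X^\theta\ge\abs X^\theta,\]
since $L\theta\le1$ and $\theta\le1$. This proves Theorem~\ref{thm:balls}.
\end{proof}

In Theorem~\ref{thm:balls} we have $2L^{r+1}\ge L^r(L+1)\ge\log n$, and so $\log\ac(G)=L^r\ge(\frac12\log n)^{r/(r+1)}$. Taking $r=\lceil g/2\rceil-1$ completes the proof of Theorem~\ref{thm:girth}.

Since Theorems~\ref{thm:general} and~\ref{thm:balls} are uniform in the girth, they also show roughly how much girth is needed to restore a polynomial bound.

\begin{corollary}\label{cor:threshold}
Every digraph $G$ with $n\ge4$ vertices and girth greater than $2\log\log n+3$ has $\ac(G)\ge n^{1/3}$. On the other hand, for every $\delta\in(0,1)$ there exists $c>0$ such that, for infinitely many $n$, some $n$-vertex digraph $G$ has girth at least $c\log\log n/\log\log\log n$ and $\ac(G)\le n^\delta$.
\end{corollary}

\begin{proof}
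For the first statement, apply Theorem~\ref{thm:balls} with $r=\lceil\log\log n\rceil$, so that $L\le2$. For the second, apply Theorem~\ref{thm:general} with $g$ large, $T=\lceil100g^2/\delta\rceil$, and $n$ maximum. Then $p^{3f}\le n^\delta$ and $\log\log n=O(g\log g)$. This proves Corollary~\ref{cor:threshold}.
\end{proof}

\section{Dichromatic number and quasimetrics}\label{sec:app}

The \emph{dichromatic number} of a digraph is the least number of acyclic sets that cover its vertices. Harutyunyan, Le, Newman, and Thomass\'e~\cite{HLNT} proved that, for digraphs with no directed triangle, it is bounded by a function of the stability number of the underlying graph. They conjectured that the function can be taken to be a polynomial. This is not so.

\begin{corollary}\label{cor:dichrom}
There exists $c>0$ such that for all large $\alpha$, there is a digraph with no directed triangle, with stability number at most $\alpha$, and with dichromatic number at least $\alpha^{c\log\alpha/\log\log\alpha}$.
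\end{corollary}

\begin{proof}
By Theorem~\ref{thm:triangle}, there is a digraph $G$ with no directed triangle such that $\ac(G)\le\alpha$ and $\log\abs G=\Omega((\log\alpha)^2/\log\log\alpha)$. Stable sets are acyclic, and the dichromatic number is at least $\abs G/\alpha$. This proves Corollary~\ref{cor:dichrom}.
\end{proof}

Finally, a \emph{quasimetric} satisfies the axioms of a metric except possibly symmetry. It is a \emph{quasi-ultrametric} if $\rho(x,z)\le\max(\rho(x,y),\rho(y,z))$ for all $x,y,z$. A set $S$ in a quasimetric space $(X,d)$ is \emph{$K$-ultrametric} if there is a quasi-ultrametric $\rho$ on $S$ with $d\le\rho\le Kd$ on $S$.

The metric Ramsey theorem of Bartal, Linial, Mendel, and Naor~\cite{BLMN}, sharpened by Mendel and Naor~\cite{MN}, says that every $n$-point metric space has a $K$-ultrametric subset of size $n^{1-O(1/K)}$. Without symmetry there is no polynomial bound, for any $K$.

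\begin{corollary}\label{cor:metric}
For every fixed $K\ge1$, there are $n$-point quasimetric spaces in which every $K$-ultrametric subset has size $n^{o(1)}$.
\end{corollary}

\begin{proof}
Choose an integer $g>\max(K,2)$, and let $G$ be given by the upper bound in Theorem~\ref{thm:girth}. Let $d(u,v)$ be the minimum of $g$ and the distance from $u$ to $v$ in $G$; this is a quasimetric. Let $S$ be $K$-ultrametric, witnessed by $\rho$.

Suppose that $S$ contains a directed cycle, and let $uv$ be one of its arcs. Every arc of the cycle has $\rho$-length at most $K$. Going round the cycle from $v$ to $u$, we get $d(v,u)\le\rho(v,u)\le K<g$. Hence $uv$ lies in a directed cycle of length at most $g$, a contradiction. So $S$ is acyclic, which proves Corollary~\ref{cor:metric}.
\end{proof}

\end{document}
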